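\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newcommand{\BC}{\mathbb C}\newcommand{\BR}{\mathbb R}
\newcommand{\CS}{\mathcal S}\newcommand{\CL}{\mathcal L}\newcommand{\CD}{\mathcal D}
\newcommand{\CP}{\mathcal P}\newcommand{\CW}{\mathcal W}\newcommand{\CV}{\mathcal V}
\newcommand{\CC}{\mathcal C}\newcommand{\CG}{\mathcal G}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\ind}{\mathrm{ind}}\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\vol}{\mathrm{vol}}\newcommand{\aff}{\mathrm{aff}}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\im}{im}
\newcommand{\br}{\bar r}\newcommand{\wN}{\widetilde N}\newcommand{\ep}{\epsilon}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}\newtheorem{example}[thm]{Example}
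\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Closed periods and relatively supercuspidal spectra of reductive pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a reductive subgroup of a connected reductive $p$-adic group $G$. We classify, in terms of cuspidal supports, the invariant linear forms on irreducible representations of $G$ whose coefficients have compact support on $H\backslash G$. The pair need not be symmetric or spherical, and $p$ is arbitrary. In particular, the theorem of Cai and Fan on the Flicker--Rallis pair is extended to all Galois pairs. For tame $G$ and arbitrary $H$ we also obtain a closed formula for the multiplicities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$ and let $G$ be a connected reductive group over $F$. We use the same letter for an algebraic group and its $F$-points. Every irreducible smooth representation $\pi$ of $G$ is a quotient of a normalized induction $I_P\tau$, where $P=MN$ is a parabolic subgroup and $\tau$ is an irreducible supercuspidal representation of $M$. The conjugacy class of $(M,\tau)$ is the cuspidal support of $\pi$.

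Let $H\subset G$ be a reductive subgroup. An $H$-invariant linear form on $\pi$ is \emph{relatively supercuspidal} (RSC) if its coefficients have compact support modulo $Z_GH$. A distinguished representation is RSC if all its invariant forms are. For symmetric pairs, Kato and Takano \cite{KT08} showed that RSC representations play the role of the supercuspidal ones in a relative subrepresentation theorem. Cai and Fan \cite{CF} raised the following question.

\medskip\noindent\textbf{Q:} How is the RSC spectrum described by cuspidal supports?\medskip

Their main theorem answers it for $(\GL_n(E),\GL_n(F))$, with $E/F$ quadratic: the RSC representations are the products of pairwise distinct distinguished supercuspidal representations. Their proof uses Schneider--Stuhler duality, Beuzart-Plessis's Plancherel formula and Mok's endoscopic classification. Yang \cite{Yang} then treated the symplectic and linear pairs. Constructions and existence results for symmetric pairs are in \cite{KT20,Mat,Mur,Smith}.

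We study the question for every reductive pair. Assume that $H$, which may be disconnected, contains the split centre $A_G$. Fix a finite-dimensional smooth unitary representation $\eta$ of $H$, and put
\[X=H\backslash G,\qquad \CS(X)=\ind_H^G\eta\ \subset\ C^\infty(X)=\Ind_H^G\eta .\]
The usual setting of a unitary character $\omega$ of $Z_G(F)H(F)$ is included: replace $H$ by $(Z_GH)(F)$ and let $\eta$ be induced from $\omega$. The space of RSC forms on $\pi$ is $\Hom_G(\pi,\CS(X))$, and we write $m_c(\pi)$ for its dimension. For a Gelfand pair, $\pi$ is RSC exactly when $m_c(\pi)\ne0$.

For $x\in X$, let $H_x$ be the stabilizer and $\eta_x$ the corresponding conjugate of $\eta$. Put $P_x=P\cap H_x$ and $M_x=M\cap H_x$. Let $X^M$ be the set of points fixed by $A_M$. It is a finite union of $M$-orbits. Put
\[\chi_{P,x}=\delta_{P_x}\delta_P^{-1/2},\qquad
V_P(\tau)=\bigoplus_{x\in X^M/M}\Hom_M\bigl(\tau,\ind_{M_x}^M(\eta_x\chi_{P,x})\bigr).\]
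The \emph{support} of $\phi\in V_P(\tau)$ is the union of the orbits on which its component is nonzero. To $\phi$ we attach the \emph{closed period} $\Lambda_\phi:I_P\tau\to C^\infty(X)$. On the summand indexed by $x$ it is given by an integral over a compact space,
\begin{equation}\label{closed}
\Lambda_\phi(f)(xg)=\int_{P_x\backslash H_x}\eta_x(h)^{-1}\phi(f(hg))(x)\,dh .
\end{equation}
For symmetric pairs these are the familiar closed orbit forms, see \cite{Off,KT20}.

Let $\Sigma$ be the set of reduced roots of $A_M$, and $\Sigma(P)$ the set of those in $P$. Write $\tau=\sigma_\nu$, with $\sigma$ unitary and $\nu\in\mathfrak a_M^*$. We attach two numbers to $\alpha\in\Sigma$. The first is geometric:
\[b_\alpha(x)=\sum_{i\ge1}i\bigl(\dim\mathfrak h_{x,i\alpha}-\tfrac12\dim\mathfrak g_{i\alpha}\bigr),\qquad x\in X^M.\]
The second is spectral. Let $M_\alpha\supset M$ be the Levi subgroup attached to $\alpha$ and $\mu_\alpha$ its Harish-Chandra $\mu$-function. If $\mu_\alpha(\sigma)\ne0$, put $k_\alpha(\sigma)=0$. Otherwise let $k_\alpha(\sigma)$ be the unique $k>0$ such that $\sigma_{k\alpha}$ induces reducibly to $M_\alpha$. In the latter case $N_{M_\alpha}(M)/M$ contains a reflection $w_\alpha$.

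\begin{defn}
A point $x\in X^M$ is \emph{$\sigma$-critical} if
\[|b_\alpha(x)|=k_\alpha(\sigma)\quad\text{for all }\alpha\in\Sigma,\]
and the function $\beta\mapsto b_\beta(x)$ is invariant under each $w_\alpha$ with $k_\alpha(\sigma)\neq0$.

A parabolic subgroup $P'$ with Levi factor $M$ is a \emph{negative neighbour} of $P$ if $\Sigma(P)\setminus\Sigma(P')$ contains exactly one root $\alpha$ with $k_\alpha(\sigma)\ne0$, and $\langle\nu,\alpha\rangle<0$. The standard intertwining operator $J_{P|P'}(\tau):I_{P'}\tau\to I_P\tau$ is then defined.
\end{defn}

\begin{thm}\label{main}
The map $\phi\mapsto\Lambda_\phi$ identifies $\Hom_G(I_P\tau,\CS(X))$ with the space of $\phi\in V_P(\tau)$ such that
\begin{enumerate}[(i)]
\item $\phi$ is supported on $\sigma$-critical points;
\item $\Lambda_\phi\circ J_{P|P'}(\tau)=0$ for every negative neighbour $P'$ of $P$.
\end{enumerate}
Thus the RSC forms on an irreducible quotient $\pi$ of $I_P\tau$ are exactly those of these closed periods which factor through $\pi$.
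\end{thm}

For a symmetric pair, the inclusion $A_M\subset H_x$ makes $P$ stable under the involution at $x$. So induction of distinguished supercuspidal data from stable parabolic subgroups, the expected source of RSC representations (see the introduction of \cite{Mat}), produces all of them.

\begin{cor}\label{cor}
\begin{enumerate}
\item If $\pi$ is a quotient of $I_P\sigma_\nu$ and $m_c(\pi)\ne0$, there is a $\sigma$-critical point $x$ such that $\sigma_\nu$ is $(M_x,\eta_x\chi_{P,x})$-distinguished and $\nu=\sum_{\alpha\in\Sigma(P)}b_\alpha(x)\alpha$.
\item If all $b_\alpha$ are nonnegative at the $\sigma$-critical points, then condition (ii) can be dropped, and
\[\sum_\pi m_c(\pi)\dim\Hom_G(I_P\tau,\pi)=\sum_{\substack{x\in X^M/M\\ x\ \sigma\text{-critical}}}\dim\Hom_M\bigl(\tau,\ind_{M_x}^M(\eta_x\chi_{P,x})\bigr).\]
\end{enumerate}
\end{cor}

The proof uses a Bushnell--Kutzko cover $(K,\kappa)$ for the Bernstein block of $(M,\tau)$. In full generality, the existence of covers is a theorem in a recent preprint of Nie \cite{Nie}, which also lists the cases known earlier. The argument has three parts.
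\begin{enumerate}
\item An element of $A_M$ acts on $X$ with attracting set $X^MN$ and repelling set $X^M\bar N$. This is the geometry of hyperbolic localization \cite{Bra}. It forces the $\kappa$-isotypic part of the RSC spectrum to be supported on $X^MK$ (Section \ref{sec:rsc}).
\item When $M$ is maximal, an $L^2$ estimate and analytic continuation in the character of $H$ decide which closed periods are RSC (Section \ref{sec:one}).
\item The general case follows by crossing the walls between $P$ and $\bar P$ one at a time (Section \ref{sec:gen}).
\end{enumerate}

\subsection{The Galois case}
Let $E/F$ be quadratic, let $H$ be any connected reductive $F$-group, and let $G=\mathrm{Res}_{E/F}H_E$. Let $\omega$ be a unitary character of $Z_G(F)H(F)$. A parabolic subgroup $P_0=M_0N_0$ of $H$ gives $P=P_0(E)$ and $M=M_0(E)$. Call $M$ \emph{elliptic} if $A_M=A_GA_{M_0}$ as algebraic groups. This is automatic when $H$ is an inner form of a split group.

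\begin{thm}\label{galois}
Let $\pi$ be irreducible with central character $\omega|_{Z_G}$. If $m_c(\pi)\neq0$, then $\pi$ is a summand of some $I_P\sigma$, with $M$ elliptic and $\sigma$ unitary supercuspidal of Plancherel density $\mu(\sigma)\ne0$.

For such $M$ and $\sigma$, with $Z_G$ acting by $\omega$, the RSC forms on a summand of $I_P\sigma$ are exactly the restrictions of the forms
\[f\longmapsto\int_{P_0\backslash H}\omega(h)^{-1}\ell(f(h))\,dh,\qquad \ell\in\Hom_{M_0}(\sigma,\omega).\]
Moreover $\sum_\pi[I_P\sigma:\pi]\,m_c(\pi)=\dim\Hom_{M_0}(\sigma,\omega)$.
\end{thm}

For $H=\GL_n$ the pair is Gelfand \cite{Fli}, the representation $I_P\sigma$ is irreducible, and $\mu(\sigma)\ne0$ means that the factors of $\sigma$ are distinct. We recover the main theorem of \cite{CF}, without a relative Plancherel formula or endoscopy.

\subsection{The tame case}
For the types of Kim and Yu, and for depth-zero types, the Hecke algebra has the form $\BC[\Omega,\natural]\ltimes\mathcal H(W_\aff,q)$ by \cite{AFMO1,AFMO2}. We record what we need from that work as Hypothesis (T) in Section \ref{sec:tame}. It holds for every block when $G$ splits over a tame extension and $p$ does not divide the order of the absolute Weyl group \cite{Fin}.

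Let $\ep$ be a sign character of $W_\aff$, with stabilizer $\Omega_\ep$, and let $\xi$ be a simple $\BC[\Omega_\ep,\natural]$-module. They define an irreducible representation $\pi(\ep,\xi)$ of $G$, and a finite-dimensional representation $\kappa_{\ep,\xi}$ of a subgroup $\wN_\ep\subset N_G(M)$ which is compact modulo $A_M$. Matching exponents defines a subset $X_\ep\subset X^M$, see \eqref{Xep}.

\begin{thm}\label{tame}
Let $H$ be any reductive subgroup, and let $\pi$ lie in a block satisfying (T). Then $m_c(\pi)=0$ unless $\pi$ is some $\pi(\ep,\xi)$, and
\[m_c(\pi(\ep,\xi))=\sum_{x\in X_\ep/\wN_\ep}\dim\Hom_{\wN_\ep\cap H_x}(\kappa_{\ep,\xi},\eta_x).\]
\end{thm}

\begin{remark}
Theorem \ref{tame} turns condition (ii), and the condition of factoring through $\pi$, into a character computation. We have not proved such a formula for every block of a wild group. Theorems \ref{main} and \ref{galois} and Corollary \ref{cor} do not use (T).
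\end{remark}

\subsection{Notations}
Representations are complex and, apart from $L^2$-spaces, smooth. The set of parabolic subgroups with Levi factor $M$ is $\CP(M)$, and $\bar P=M\bar N$ is opposite to $P=MN$. We write $\br_P$ for the normalized Jacquet functor along $\bar N$, which is right adjoint to $I_P$. The space $\mathfrak a_M^*$ carries a Weyl-invariant inner product. It is identified with the group of positive characters of $M$, so that $s\alpha$ restricts to $|\alpha|^s$ on $A_M$. For a compact group $C$, the averaging operator is $e_C$.

\section{Preliminaries}

\subsection{Covers}
Let $\tau$ be an irreducible supercuspidal representation of $M$. For subgroups $K,S\subset G$, put $K_S=K\cap S$.

\begin{thm}[{\cite[Theorem 1.2]{Nie}}]\label{cover}
There are a compact open subgroup $K\subset G$ and an irreducible representation $\kappa$ of $K$ with the following properties.
\begin{enumerate}[(a)]
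\item The restriction $\kappa_M$ of $\kappa$ to $K_M$ is irreducible and is a type for $[M,\tau]_M$. The pair $(K,\kappa)$ is a cover of $(K_M,\kappa_M)$ and a type for $[M,\tau]_G$.
\item For every $P\in\CP(M)$ one has $K=K_{\bar N}K_MK_N$, and $\kappa$ is trivial on $K_N$ and $K_{\bar N}$.
\item For every smooth representation $Y$ and every $P\in\CP(M)$, the projection $Y^\kappa\to(\br_PY)^{\kappa_M}$ of isotypic parts is bijective.
\end{enumerate}
\end{thm}

We identify the two spaces in (c). For a Levi subgroup $L\supset M$, the pair $(K_L,\kappa|_{K_L})$ is a cover in $L$, and the identifications are transitive \cite[(8.5)]{BK}.

Let $\theta_P(a)$ be the automorphism of $Y^\kappa$ given by the action of $a\in A_M$ on $\br_PY$. Call $a$ \emph{$P$-positive} if $|\alpha(a)|>1$ for $\alpha\in\Sigma(P)$, and $aK_Na^{-1}\supset K_N$, $aK_{\bar N}a^{-1}\subset K_{\bar N}$. For such $a$,
\begin{equation}\label{theta}
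\theta_P(a)=\delta_P(a)^{1/2}e_{K_{\bar N}}a=\delta_P(a)^{1/2}e_\kappa ae_\kappa ,
\end{equation}
where $e_\kappa$ is the isotypic projector. If $Y$ is unitary, it follows that $\theta_P(a)^*=\theta_{\bar P}(a^{-1})$.

We use the following consequences of Bernstein's theory \cite[Chapter VI]{Ren}.
\begin{itemize}
\item There is a canonical duality $\br_P(Y^\vee)=(\br_{\bar P}Y)^\vee$. On isotypic parts it is the original pairing of $Y^\vee$ with $Y$, by \eqref{theta} and Casselman's asymptotic formula.
\item For $v\in\tau^{\kappa_M}$, let $f_v\in(I_P\tau)^\kappa$ be the function supported on $PK$ and equal to $v$ on $K_{\bar N}$. Up to a fixed constant, the map $\tau\to\br_PY$ adjoint to $\Lambda:I_P\tau\to Y$ sends $v$ to $\Lambda(f_v)$. Hence each nonzero $f_v$ generates $I_P\tau$.
\item An element of the Bernstein centre of $G$ acts on $\br_PY$ by the same function of the cuspidal support.
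\end{itemize}
Evaluation at $1$ factors through $\br_{\bar P}I_P\tau$. Therefore
\begin{equation}\label{eval}
\theta_P(a)f_v=\tau(a)f_v,\qquad(\theta_{\bar P}(a)f_v)(1)=\tau(a)v .
\end{equation}

\subsection{Reducibility in corank one}
Suppose that $M$ is maximal and $\Sigma(P)=\{\alpha\}$. Let $w$ represent the nontrivial element of $N_G(M)/M$. If there is none, terms involving $w$ are omitted throughout. By the geometric lemma \cite{BZ}, there are exact sequences
\begin{equation}\label{geom}
0\to\tau\to\br_PI_P\tau\to{}^w\tau\to0,\qquad 0\to{}^w\tau\to\br_{\bar P}I_P\tau\to\tau\to0 .
\end{equation}

\begin{thm}[{\cite[\S5.4]{Sil1}, \cite{Sil2}, \cite[\S7]{Cas}}]\label{HC}
Let $\tau=\sigma_{s\alpha}$, with $\sigma$ unitary and $s$ real.
\begin{enumerate}[(a)]
\item If $\mu(\sigma)\ne0$, then $J_{P|\bar P}(\tau)$ is defined and invertible, and the sequences \eqref{geom} split. For $s\ne0$, the representation $I_P\tau$ is irreducible.
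\item If $\mu(\sigma)=0$, then $w$ exists, ${}^w\sigma\cong\sigma$, and the sequences \eqref{geom} do not split at $s=0$. The operator $J_{P|\bar P}(\tau)$ is defined for $s\neq0$. There is $k>0$ such that $I_P\tau$ is reducible exactly for $s=\pm k$. At these points it is indecomposable of length two, its socle is the image of $J_{P|\bar P}(\tau)$, and its irreducible quotient $\pi$ has $\br_P\pi=\tau$ and $\br_{\bar P}\pi={}^w\tau$.
\end{enumerate}
Up to twisting by characters of $G$, the function $\mu$ has finitely many zeros in an inertial class.
\end{thm}

\section{Relatively supercuspidal representations}\label{sec:rsc}

Passing to a Levi subgroup destroys unitarity, so we enlarge the setting in this section and the next. A \emph{reductive $G$-space} is a finite disjoint union $X$ of spaces $H_i\backslash G$, with $H_i\supset A_G$ reductive, together with an equivariant bundle $\CL=\CL_0\otimes\CD$. Here $\CL_0$ is unitary of finite rank, and $\CD$ is the line bundle given by positive characters of the $H_i$. The spaces of sections are still denoted by $\CS(X)\subset C^\infty(X)$.

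\subsection{Fixed points}
The variety of $A_M$-fixed points has tangent space $\mathfrak m/\mathfrak m_x$ at $x$. So the $M$-orbits in $X^M$ are open. They are finite in number by the finiteness of Galois cohomology. The group $M_x$ is reductive, being the centralizer of a torus in $H_x$. Let $\CL_P$ be $\CL|_{X^M}$ twisted by the characters $\chi_{P,x}$. Then $(X^M,\CL_P)$ is a reductive $M$-space, and
\[V_P(\tau)=\Hom_M(\tau,\CS(X^M,\CL_P)).\]
The torus $A_M$ acts on $\CS(X^M,\CL_P)$ semisimply, with finitely many characters. Hence the supercuspidal part of this representation is semisimple.

Since $H_i$ is reductive, $X$ has a closed equivariant embedding in an algebraic representation $V$ of $G/A_G$. From now on, a $P$-positive element $a$ is also required to satisfy $|\chi(a)|\ne1$ for every nontrivial weight $\chi$ of $A_M$ in $V$.

\begin{lem}\label{attr}
The set $X^MN$ is closed, and $X^MN\cap X^M\bar N=X^M$. Let $a$ be $P$-positive. As $n\to\infty$, we have $xua^n\to x$ for $x\in X^M$, $u\in N$, and $ya^n\to\infty$ for $y\notin X^MN$. Both limits are uniform on compact sets.
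\end{lem}
\begin{proof}
Write $V=V_+\oplus V_0\oplus V_-$, where $a$ contracts $V_+$ and expands $V_-$, and $V_0=V^{A_M}$. The space $V_0+V_+$ is $P$-stable. For $x\in X^M$ we have $xN\subset x+V_+$ and $x\bar N\subset x+V_-$. So it is enough to show that $X\cap(V_0+V_+)\subset X^MN$.

For $y$ in this intersection, $ya^n$ tends to some $x\in X^M$. For large $n$ we can write $ya^n=x\bar umu$ with $\bar u\in\bar N$, $m\in M$, $u\in N$. Then $x\bar u\in(V_0+V_+)\cap(x+V_-)=\{x\}$, and $y\in X^MN$.
\end{proof}

Restriction to $X^M\bar N$, followed by integration along the orbits $x\bar N$, gives a surjection
\[R_P:\br_P\CS(X)\longrightarrow\CS(X^M,\CL_P).\]
Integration identifies the $\bar N$-coinvariants of $\CS(X^M\bar N)$ with the target, as in \cite[\S5]{BZ}. So the kernel of $R_P$ is the image of $\CS(X\setminus X^M\bar N)$. Transposing $R_{\bar P}$ for the dual bundle gives an injection
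\[E_P:C^\infty(X^M,\CL_P)\longrightarrow\br_PC^\infty(X).\]
We normalize Haar measures so that they are product measures on the big cells of $G$ and of the $H_x$. The maps $R_P$ and $E_P$ make sense for every parabolic subgroup, and they are transitive by Fubini's theorem. Pairing \eqref{closed} with a test function and unfolding shows that $\Lambda_\phi$ is adjoint to $E_P\circ\phi$. In particular, $\phi\mapsto\Lambda_\phi$ is injective. We call $\phi$ \emph{compact} if $\Lambda_\phi$ takes values in $\CS(X)$.

\subsection{The support of isotypic vectors}
Fix a cover $(K,\kappa)$. Let $\CW$ be the space of $\Phi\in\CS(X)^\kappa$ supported on $X^MK$.

\begin{lem}\label{core}
\begin{enumerate}[(a)]
\item We have $X^MNK\cap X^M\bar NK=X^MK$, and $xN\cap X^MK=xK_N$ for $x\in X^M$.
\item Restriction is a bijection $\CW\to\CS(X^M,\CL)^{\kappa_M}$. For $\Phi\in\CW$ we have $R_P\Phi(x)=\vol(xK_{\bar N})\Phi(x)$. In particular, $R_P$ maps $\CW$ bijectively onto $\CS(X^M,\CL_P)^{\kappa_M}$.
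\item For $\Phi\in\CW$, the section $E_PR_P\Phi\in C^\infty(X)^\kappa$ is supported on $X^MNK$ and equals $\Phi$ on $X^MK$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $u\in N$, and suppose that $xu\in X^M\bar NK=X^M\bar NK_N$. Then $xuu_1\in X^M\bar N$ for some $u_1\in K_N$. Lemma \ref{attr} gives $xuu_1=x$. This proves (a).

In the same way, suppose that $xum\bar u=x'$, with $x,x'\in X^M$ and $um\bar u\in K_NK_MK_{\bar N}$. Then $xu=x$, $x'\bar u=x'$ and $xm=x'$. Thus $X^MK/K=X^M/K_M$, and $K\cap H_x$ has an Iwahori decomposition. The groups $N\cap H_x$ and $\bar N\cap H_x$ act trivially on the fibre at $x$, since elements of $A_M\subset H_x$ contract them. Hence every $\kappa_M$-isotypic section on $X^M$ extends uniquely to an element of $\CW$. The formula for $R_P$ follows from (a) applied to $\bar P$.

For (c), pair with a $\kappa^\vee$-isotypic test section $f$ of the dual bundle:
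\[\langle E_PR_P\Phi,f\rangle=\langle R_P\Phi,R_{\bar P}f\rangle .\]
This is zero if $f$ vanishes on $X^MNK$. If $f$ is supported on $X^MK$, it equals $\langle\Phi,f\rangle$ by (b), because the Iwahori decompositions of $K$ and $K\cap H_x$ give $\vol(xK)=\vol(xK_N)\vol(xK_M)\vol(xK_{\bar N})$.
\end{proof}

\begin{lem}\label{asymp}
Let $\theta=\theta_P(a)$ with $a$ $P$-positive. For $f\in\CS(X)^\kappa$ and $y\in X$,
\[(\theta^nf)(y)=(\theta^nE_PR_Pf)(y)\quad\text{for all large }n.\]
In particular, $(\theta^nf)(y)=0$ for large $n$ if $R_Pf=0$ or if $y\notin X^MNK$.
\end{lem}
\begin{proof}
By Lemma \ref{core}(b), it is enough to treat the two cases $R_Pf=0$ and $f\in\CW$.

In the first case, $f$ has the same class in $\br_P\CS(X)$ as a $\kappa_M$-isotypic element $f_1$ of $\CS(X\setminus X^M\bar N)$. For large $n$ the section $a^nf_1$ is fixed by $K_N$, so $e_{K_{\bar N}}a^nf_1$ is $\kappa$-isotypic. By Theorem \ref{cover}(c), it is a nonzero multiple of $\theta^nf$. It vanishes at $y$ for large $n$, since $(\supp f_1)a^{-n}$ leaves every compact set.

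In the second case, $f_2=E_PR_Pf-f$ is supported on $X^MNK_{\bar N}\setminus X^MK$. The value $(\theta^nf_2)(y)$ is a multiple of $\int_{K_{\bar N}}f_2(y\bar ua^n)\,d\bar u$. If $y\bar ua^n$ lies in $X^MNK_{\bar N}$, it lies in $y'a^nK_{\bar N}$ for some $y'$ in the compact set $yK\cap X^MN$. For large $n$, all these points $y'a^n$ lie in $X^MK$ by Lemma \ref{attr}. So the integrand is zero.
\end{proof}

\begin{prop}\label{key}
\begin{enumerate}[(a)]
\item A section $f\in\CS(X)^\kappa$ generates a representation of finite length if and only if it is $\theta_P(a)$-finite for some $P$ and some $P$-positive $a$. In that case $f\in\CW$, and $f=E_PR_Pf$ for every $P\in\CP(M)$.
\item Every $G$-map $I_P\tau\to\CS(X)$ equals $\Lambda_\phi$, where $\phi$ is its adjoint followed by $R_P$.
\item Let $0\ne v\in\tau^{\kappa_M}$. Then $\phi\in V_P(\tau)$ is compact if and only if $E_P\phi(v)$ is supported on $X^M\bar NK$.
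\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $f$ is $\theta$-finite, with $\theta=\theta_P(a)$. Then so is $f'=f-E_PR_Pf$. As $\theta$ is invertible, $f'$ lies in the span of $\{\theta^nf':n\ge n_0\}$ for every $n_0$. Lemma \ref{asymp} gives $f'=0$. Since $R_Pf$ lies in a finite sum of irreducible representations, $f$ lies in a finite sum of images of closed periods. So it generates a representation of finite length.

Conversely, such an $f$ is finite under every $\theta_P(a)$, by admissibility. Hence $f=E_PR_Pf$ for every $P$. Applying Lemma \ref{core} to $P$ and $\bar P$ gives $f\in\CW$. This proves (a), and with it (b) and one direction of (c).

If $E_P\phi(v)$ is supported on $X^M\bar NK$, it lies in $\CW$ by Lemma \ref{core}. It generates the image of $\Lambda_\phi$, so $\phi$ is compact.
\end{proof}

\section{The corank one case}\label{sec:one}

Let $M$ be maximal in $G$, with $\Sigma(P)=\{\alpha\}$. Write $\tau=\sigma_\nu$ and put
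\[s=\langle\nu,\alpha\rangle/\langle\alpha,\alpha\rangle,\qquad k=k_\alpha(\sigma),\qquad b=b_\alpha .\]
Choose a $P$-positive element $a$ in the split torus $(A_M\cap G_{\mathrm{der}})^\circ$, so that $waw^{-1}=a^{-1}$. Put
\[\theta=\theta_P(a),\qquad\bar\theta=\theta_{\bar P}(a^{-1}),\qquad z=\tau(a).\]
Then $|z|=|\alpha(a)|^s$. Conjugation by $w$ takes $\phi\in V_P(\tau)$ to ${}^w\phi\in V_{\bar P}({}^w\tau)$, and the two closed periods have the same image.

\begin{lem}\label{bound}
Suppose that $\CL$ is unitary and $\nu=k\alpha$. There is an element $\zeta$ of the Bernstein centre, with $\zeta(\tau)=1$, such that the operators $z^{-n}\zeta\theta^n$ and $z^{-n}\zeta\bar\theta^n$, $n\geq0$, are uniformly bounded on $L^2(X)^\kappa$.
\end{lem}
\begin{proof}
We have $\bar\theta=\theta^*$. Suppose first that there is no $w$ preserving the inertial class of $\tau$. Then $k=0$, and $\tau'\mapsto\tau'(a)$ belongs to the Bernstein centre. So $\bar\theta=\theta^{-1}$, and we can take $\zeta=1$.

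Otherwise $Z=\theta+\theta^{-1}=\bar\theta+\bar\theta^{-1}$ is central and self-adjoint. Let $\Pi$ be the set of irreducible unitary representations in the block which are weakly contained in $L^2(X)$. The norm of a Hecke operator on $L^2(X)^\kappa$ is the supremum of its norms on the members of $\Pi$. Only finitely many characters of $A_G$ occur in $\Pi$.

\emph{Step 1. Apart from finitely many cuspidal supports, every $\pi\in\Pi$ is a summand of some $I_P\sigma'$ with $\sigma'$ unitary.} Choose a nonzero polynomial $Q$ such that $R_P$ and $R_{\bar P}$ vanish on $Q(Z)\CS(X)^\kappa$. Let $U_n$ be the Chebyshev polynomials, defined by $U_n(t+t^{-1})=(t^{n+1}-t^{-n-1})/(t-t^{-1})$. Then
\[U_n(Z)(\theta-\bar\theta)=\theta^{n+1}-\bar\theta^{n+1}.\]
Let $f\in\CS(X)^\kappa$ and $g=(\theta-\bar\theta)Q(Z)f$. By Lemma \ref{asymp}, $\langle U_n(Z)g,g\rangle=0$ for large $n$. So the spectral measure of $Z$ at $g$ is a polynomial multiple of the semicircle measure on $[-2,2]$. Hence $\psi(Z)Q(Z)(\theta-\bar\theta)=0$ on $L^2(X)^\kappa$ for every continuous $\psi$ vanishing on $[-2,2]$.

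It follows that $\theta=\bar\theta$ on each $\pi\in\Pi$ with $Z(\pi)\notin[-2,2]$ and $Q(Z(\pi))\ne0$. By \eqref{eval}, this equality fails on $I_P\tau'$ when $|\tau'(a)|\ne1$. So such a $\pi$ is a constituent of a reducible $I_P\tau'$, and Theorem \ref{HC} leaves finitely many possibilities. If $Z(\pi)\in[-2,2]$, the cuspidal support of $\pi$ is unitary. This proves Step 1.

\emph{Step 2. The choice of $\zeta$.} The relevant $\sigma'$ range over finitely many circles. With $t=\sigma'(a)$, we have on $(I_P\sigma')^\kappa$
\[\theta^n=t^n+(t^n-t^{-n})\,\frac{\theta-t}{t-t^{-1}} .\]
The matrix of $\theta$ is analytic in $\sigma'$, and $t-t^{-1}$ has finitely many zeros, all simple. Choose $\zeta$ with $\zeta(\tau)=1$ which vanishes at these zeros and at the exceptional supports of Step 1, except at the support $(M,\tau)$ itself.

If $k=0$ and $z^2=1$, then $\theta-t$ vanishes at $\sigma$ and ${}^w\sigma$, by Theorem \ref{HC}(a). So in all cases $\zeta\theta^n$ is uniformly bounded on the circles. If $k>0$, then $\theta$ acts on each constituent of $I_P\tau$ by $z$ or $z^{-1}$, and $|z|>1$. This proves the bound for $\theta$. The bound for $\bar\theta$ follows by taking adjoints in each $\pi\in\Pi$.
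\end{proof}

\begin{lem}\label{unitary}
Under the assumptions of Lemma \ref{bound}, every $\phi\in V_P(\tau)$ is compact.
\end{lem}
\begin{proof}
Let $0\neq v\in\tau^{\kappa_M}$, and choose $\Phi\in\CW$ with $R_P\Phi=\phi(v)$. The sections $z^{-n}\theta^n\zeta\Phi$ are bounded in $L^2(X)$. By Lemma \ref{asymp} they converge pointwise to $E_P\phi(v)$. So the image $Y$ of $\Lambda_\phi$ lies in $L^2(X)$, and is therefore semisimple. By Theorem \ref{HC}, the operator $\bar\theta$ is diagonalizable on $Y^\kappa$, with eigenvalues of modulus $|z|$.

Let $\Psi\in Y^\kappa$ be an eigenvector with eigenvalue $z'$, and let $y\notin X^M\bar NK$. For any $f\in\CS(X)^\kappa$, Lemma \ref{asymp} for $\bar P$ gives
\[\Psi(y)=\bigl(z'^{-n}\bar\theta^n\zeta(\Psi-f)\bigr)(y)\quad\text{for large }n.\]
Thus $|\Psi(y)|\le C\|\Psi-f\|$, with $C$ independent of $f$. So $\Psi(y)=0$, and Proposition \ref{key}(c) applies.
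\end{proof}

We now drop the assumption that $\CL$ is unitary.

\begin{prop}\label{one}
A nonzero $\phi\in V_P(\tau)$ is compact if and only if one of the following holds:
\begin{enumerate}
\item[$(0)$] $k=0$, and $b=0$ on $\supp\phi$;
\item[$(+)$] $k>0$, and $b=s=k$ on $\supp\phi$;
\item[$(-)$] $k>0$, $b=s=-k$ on $\supp\phi$, and $\Lambda_\phi\circ J_{P|\bar P}(\tau)=0$.
\end{enumerate}
In the last two cases the image of $\Lambda_\phi$ is irreducible.
\end{prop}
\begin{proof}
\emph{Deformation.} Let $O$ be an $M$-orbit in $\supp\phi$. Let $d$ be the positive character of $M$ through which $A_M$ acts on $\CD|_O$. For $t\in\BC$ put $\CL^t=\CL_0\otimes\CD^t$ and $\tau_t=\sigma_{b(O)\alpha}\otimes d^t$. Then $\CL^1=\CL$ and $\tau_1=\tau$. Let $B_t$ be the space of $\kappa_M$-isotypic vectors in the $\tau_t$-isotypic part of $\CS(O,\CL^t_P)$.

Only finitely many unramified twists of $\tau$ have an $A_M$-character occurring in $\CL_P^0|_O$. The Bernstein centre of $M$ separates $\tau_0$ from the others. So there is $h\in C_c^\infty(M)$ such that $hd^{-t}$ acts as a projector onto $B_t$, for every $t$. Trivialize $\CD$ by a positive $K$-invariant section. Applying these projectors, we extend each vector of any $B_{t_0}$ to an entire family $\varphi_t\in B_t$, lying in a fixed finite-dimensional space of sections. The values $(E_P\varphi_t)(y)$ are entire in $t$. We obtain two facts.
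\begin{enumerate}[(A)]
\item If all elements of $V_P(\tau_t)$ supported on $O$ are compact for $t$ in an interval of $i\BR$, then this holds for all $t$. This follows from Proposition \ref{key}(c).
\item $B_0\ne0$. Indeed $B_1\ne0$, and we can take the leading Taylor coefficient at $0$ of a nonzero family.
\end{enumerate}

\emph{Sufficiency.} In cases $(0)$ and $(+)$ we treat each orbit $O$ separately. In case $(0)$, we have $\mu(\tau_t)\ne0$ for small $t\in i\BR$. In case $(+)$, the equality $b=s$ gives $d(a)=1$, so $d$ extends to $G$ and $k_\alpha(\sigma d^t)=k$ for $t\in i\BR$. In both cases Lemma \ref{unitary} and (A) apply.

In case $(-)$, the image $Y$ of $\Lambda_\phi$ is the irreducible quotient of $I_P\tau$, and $\br_{\bar P}Y={}^w\tau$. So $Y^\kappa$ lies in the image of $E_{\bar P}\circ{}^w\phi$, and is supported on $X^M\bar NK$. Hence $\phi$ is compact.

\emph{Necessity.} Let $\phi$ be compact, and let $Y$ be the image of $\Lambda_\phi$. Then $Y^\kappa\subset\CW$. By Lemma \ref{core}(b), the operators $\theta$ and $\bar\theta$ act on $Y^\kappa$ pointwise. At $x\in X^M$ they are
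\[\eta_x(a)|\alpha(a)|^{b(x)}\quad\text{and}\quad\eta_x(a)^{-1}|\alpha(a)|^{b(x)},\]
where $\eta_x$ is the action on the fibre of $\CL$.

Suppose that $b(x)\ne0$ for some $x\in\supp\phi$. Applying a polynomial in $\theta\bar\theta$ to $E_P\phi(v)$, we obtain $0\ne\Psi\in Y^\kappa$ with
\[\theta\Psi=z\Psi,\qquad\bar\theta\Psi=z^{-1}|\alpha(a)|^{2b(x)}\Psi .\]
By \eqref{geom}, the second eigenvalue must be $z$. So $s=b(x)\neq0$. If $\Lambda_\phi$ were injective, then $\Psi$ would be the image of some $f_{v'}$, and \eqref{eval} would give $z=z^{-1}$, which is false. So $I_P\tau$ is reducible, $s=\pm k$, and $Y$ is its irreducible quotient. Now $\theta\bar\theta=z^2$ on $Y^\kappa$, so $b=s$ on all of $\supp\phi$. We are in case $(+)$ or $(-)$.

Suppose that $b=0$ on $\supp\phi$. We must show that $\mu(\sigma)\ne0$. If $s=0$ and $\mu(\sigma)=0$, then $Y=I_P\tau$, and $\br_PY$ is not semisimple. This is impossible, since $R_P$ embeds it in $\CS(X^M,\CL_P)$. If $s\ne0$, then $d(a)\ne1$. So $\mu(\tau_t)\ne0$ on some interval of $i\BR$. By Lemma \ref{unitary}, (A) and (B), the bundle $\CL_0$ has a nonzero compact element of $V_P(\sigma)$. The case $s=0$ now gives $\mu(\sigma)\ne0$.
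\end{proof}

\begin{lem}\label{cross}
Let $\phi\in V_P(\tau)$ be compact, and let $v\in\tau^{\kappa_M}$.
\begin{enumerate}[(a)]
\item If $k>0$, then $E_P\phi(v)\in E_{\bar P}(\im{}^w\phi)$ and $\supp{}^w\phi=\supp\phi$.
\item If $k=0$, define $\phi'\in V_{\bar P}(\tau)$ by $\Lambda_{\phi'}=\Lambda_\phi\circ J_{P|\bar P}(\tau)$. Then $E_P\phi(v)\in E_{\bar P}(\im\phi'+\im{}^w\phi)$. The supports of $\phi$ and $\phi'$ agree outside $\supp{}^w\phi$. They agree everywhere unless ${}^w\tau\cong\tau$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $\phi$ and $v$ are nonzero. Put $\Psi=E_P\phi(v)\in\CW$. Then $\Psi=E_{\bar P}R_{\bar P}\Psi$, and $R_{\bar P}\Psi$ has the same support as $R_P\Psi=\phi(v)$. As $\tau$ is irreducible, $\phi(v)$ is nonzero on every $M$-orbit in $\supp\phi$.

In (a), the image $Y$ of $\Lambda_\phi$ has $\br_{\bar P}Y={}^w\tau$. So $R_{\bar P}\Psi\in\im{}^w\phi$, and both claims follow.

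In (b), the element $\phi'$ exists by Proposition \ref{key}(b). The map adjoint to $J_{P|\bar P}(\tau)$ splits the second sequence of \eqref{geom}, up to a nonzero constant. Since $f_v(1)\ne0$, we get
\[R_{\bar P}\Psi=\phi'(v')+{}^w\phi(v'')\quad\text{with }v'\ne0 .\]
This gives the first two claims. If ${}^w\tau\not\cong\tau$, the two terms cannot cancel on any orbit. So $\supp\phi'\subset\supp\phi$, and the reverse inclusion follows by symmetry.
\end{proof}

\section{The general case}\label{sec:gen}

We return to $X=H\backslash G$ with $\eta$ unitary. Comparing absolute values of central characters gives
\begin{equation}\label{nu}
\nu=\sum_{\beta\in\Sigma(P)}b_\beta(x)\beta\qquad\text{for }\phi\in V_P(\sigma_\nu),\ x\in\supp\phi .
\end{equation}
Suppose that $\alpha$ is simple for $P$ and $k_\alpha(\sigma)\ne0$. Then $w_\alpha$ permutes $\Sigma(P)\setminus\{\alpha\}$. So if $x$ in \eqref{nu} is $\sigma$-critical, we have
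\begin{equation}\label{sb}
\langle\nu,\alpha\rangle/\langle\alpha,\alpha\rangle=b_\alpha(x).
\end{equation}

Let $P,P'\in\CP(M)$ be adjacent along $\alpha\in\Sigma(P)$. Put $L=M_\alpha$ and $Q=LP=LP'$. We will apply Section \ref{sec:one} to the reductive $L$-space $(X^L,\CL_Q)$. Its space of closed periods for $P\cap L$ is again $V_P(\tau)$. Denote these periods by $\Lambda^L_\phi$. By transitivity, $\Lambda_\phi$ is adjoint to $E_Q\circ\Lambda_\phi^L$. This has two consequences.
\begin{itemize}
\item If $\phi$ is compact for $G$, it is compact for $L$. Indeed, by Proposition \ref{key}(b) for $G$ and for $L$, the map $\Lambda^L_\phi$ is the adjoint $I^L_{P\cap L}\tau\to\br_Q\CS(X)$ of $\Lambda_\phi$, followed by $R_Q$.
\item An identity $\Lambda_\phi\circ J_{P|P'}=\Lambda_{\phi'}$, possibly with $\phi'=0$, holds for $G$ if and only if it holds for $L$. Indeed, $E_Q$ is injective and $J_{P|P'}$ is induced from $L$.
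\end{itemize}
We also use the factorization of intertwining operators along galleries \cite[IV.3]{Wal}. By Theorem \ref{HC}(a), the factors with $k_\alpha(\sigma)=0$ are invertible.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{key}(b), we have to show that $\phi$ is compact if and only if it satisfies (i) and (ii).

\emph{Necessity.} Let $S_P(\tau)$ be the union of the supports of the compact elements of $V_P(\tau)$. Let $P'$ be adjacent to $P$ along $\alpha$. Proposition \ref{one} gives $|b_\alpha|=k_\alpha(\sigma)$ on $S_P(\tau)$. Lemma \ref{cross} gives the following.
\begin{itemize}
\item If $k_\alpha(\sigma)=0$, then $S_P(\tau)\subset S_{P'}(\tau)$.
\item If $k_\alpha(\sigma)\ne0$, then $S_P(\tau)\subset S_{P'}({}^{w_\alpha}\tau)$, and $S_P(\tau)$ is stable under $w_\alpha$.
\end{itemize}
In both cases the unitary part $\sigma$ is unchanged. Iterating, we find for every $P''\in\CP(M)$ some $\nu''$ with $S_P(\tau)\subset S_{P''}(\sigma_{\nu''})$. Each $\alpha\in\Sigma$ is simple for some $P''$. So $|b_\alpha|=k_\alpha(\sigma)$ on $S_P(\tau)$ for all $\alpha$.

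By \eqref{nu}, the sum $\sum_{\Sigma(P'')}b_\beta(x)\beta$ is constant on $S_P(\tau)$ for every $P''$. Subtracting these sums for adjacent parabolic subgroups shows that every $b_\beta$ is constant on $S_P(\tau)$. The same is true on each $S_{P''}(\sigma_{\nu''})$. If $k_\alpha(\sigma)\ne0$, choose $P''$ for which $\alpha$ is simple. Then $S_{P''}(\sigma_{\nu''})$ is $w_\alpha$-stable, so $\beta\mapsto b_\beta(x)$ is $w_\alpha$-invariant on it. This proves (i).

Let $P'$ be a negative neighbour. A minimal gallery from $P$ to $P'$ crosses exactly one wall with $k_\alpha(\sigma)\ne0$, say between $P_1$ and $P_2$. The map $\Lambda_\phi\circ J_{P|P_1}$ is a compact closed period. If it is nonzero, it falls under case $(-)$ of Proposition \ref{one} at this wall. So it kills the image of $J_{P_1|P_2}$. This proves (ii).

\emph{Sufficiency.} Call $\phi$ \emph{good} if it satisfies (i) and (ii). This property is preserved under conjugation by $N_G(M)$. For $P\in\CP(M)$, let $\CG_P\subset C^\infty(X)^\kappa$ be the span of the sections $E_P\phi(v)$, where $\tau$ runs through the inertial class, $\phi\in V_P(\tau)$ is good, and $v\in\tau^{\kappa_M}$. We claim that $\CG_P\subset\CG_{P'}$ when $P'$ is adjacent to $P$, say along $\alpha$.

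Let $\phi$ be good. By (i), (ii), \eqref{sb} and Proposition \ref{one}, it is compact for $L=M_\alpha$. Apply Lemma \ref{cross} in $L$, and then apply $E_Q$.

If $k_\alpha(\sigma)\ne0$, we get $E_P\phi(v)\in E_{P'}(\im{}^w\phi)$, and ${}^w\phi$ is good.

If $k_\alpha(\sigma)=0$, we get $E_P\phi(v)\in E_{P'}(\im\phi'+\im{}^w\phi)$, and it remains to see that $\phi'$ is good. Its support lies in $\supp\phi$, or in $\supp\phi\cup\supp{}^w\phi$ when ${}^w\tau\cong\tau$. In both cases it consists of $\sigma$-critical points. The groups $P$ and $P'$ have the same negative neighbours $P''$, and $J_{P|P'}J_{P'|P''}$ is a multiple of $J_{P|P''}$. So $\phi'$ satisfies (ii) as well.

The claim gives $\CG_P\subset\CG_{\bar P}$. Hence every element of $\CG_P$ is supported on $X^M\bar NK$. By Proposition \ref{key}(c), every good $\phi$ is compact.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
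Part (1) follows from Theorem \ref{main} and \eqref{nu}. For (2), let $\phi\neq0$ satisfy (i), and let $x\in\supp\phi$. Suppose that $P$ has a negative neighbour, and take $\alpha$ and $P_1$ as in the proof above. The roots separating $P$ from $P_1$ have $b_\beta(x)=0$. So \eqref{nu} and \eqref{sb} hold for $P_1$, and $b_\alpha(x)<0$, contrary to the assumption. Thus (ii) is empty. The formula follows, since a subrepresentation of $\CS(X)$ of finite length is unitary and hence semisimple.
\end{proof}

\section{The Galois case}

\begin{proof}[Proof of Theorem \ref{galois}]
Suppose that $X^M\ne\emptyset$. After conjugation, $A_M\subset Z_GH$ as algebraic groups. Then $A_M=A_GA'$ for a split torus $A'\subset H$. So every $P\in\CP(M)$ is defined by a cocharacter of $H$. Hence $P=P_0(E)$ and $M=M_0(E)$, with $M$ elliptic. Conversely, $X^M$ contains the base point when $M$ is elliptic.

The same reasoning applies at any point of $X^M$. Two parabolic pairs of $H$ which are conjugate over $E$ are conjugate over $F$. So the inverse image of $X^M$ in $G$ is $HM$, and $\CS(X^M,\CL)=\ind_{Z_GM_0}^M\omega$.

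As an $H$-module, $\mathfrak g\cong\mathfrak h\oplus\mathfrak h$. Therefore $b_\alpha=0$ and $\chi_{P,x}=1$. By \eqref{nu} we have $\nu=0$. A point is $\sigma$-critical if and only if all $\mu_\alpha(\sigma)$ are nonzero. By the product formula \cite[V.2]{Wal}, this means $\mu(\sigma)\ne0$.

It remains to identify $V_P(\sigma)$ with $\Hom_{M_0}(\sigma,\omega)$, in which it embeds. The supercuspidal part of $\ind_{Z_GM_0}^M\omega$ is semisimple. So $\Hom_{M_0}(\sigma,\omega)$ is the conjugate dual of $V_P(\sigma)$. It is finite-dimensional by \cite{Del}, so the embedding is onto. Now apply Theorem \ref{main} and Corollary \ref{cor}(2).
\end{proof}

\section{The tame case}\label{sec:tame}

\subsection{The Hecke algebra}
We first state the hypothesis on the block $[M,\tau]_G$.

\medskip\noindent\textbf{(T).} There are a type $(K_M,\kappa_M)$ for $[M,\tau]_M$ and a group $\wN\subset N_G(M)$ which contains $A_MK_M$ with finite index and normalizes $K_M$ and the class of $\kappa_M$. The group $\widetilde W=\wN/K_M$ acts on an affine space under $\mathfrak a_M$, with $A_M$ acting by the usual translations, and preserves a locally finite arrangement of hyperplanes. Each chamber $C$ carries a cover $(K_C,\kappa_C)$ of $(K_M,\kappa_M)$. The groups $K_C$ have the same volume, and $K_{gC}=gK_Cg^{-1}$ for $g\in\wN$. Moreover:
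\begin{enumerate}[(T1)]
\item Along a segment in a $P$-positive direction, $K_C\cap N$ increases and $K_C\cap\bar N$ decreases.
\item $\widetilde W=\Omega\ltimes W_\aff$. Here $W_\aff$ is an affine Weyl group whose reflection hyperplanes, the \emph{mirrors}, belong to the arrangement, and $\Omega$ stabilizes the alcove containing a fixed chamber $C_0$. Let
\[\Theta_{C'|C}:\Hom_{K_C}(\kappa_C,Y)\to\Hom_{K_{C'}}(\kappa_{C'},Y)\]
be averaging over $K_{C'}$, multiplied by $[K_{C'}:K_C\cap K_{C'}]^{1/2}$. Then $\Theta_{C''|C'}\Theta_{C'|C}=\Theta_{C''|C}$ whenever no mirror separates $C'$ from both $C$ and $C''$.
\item There are unitary operators $\gamma_g$, for $g\in\wN$, with $\gamma_g\kappa_M(m)\gamma_g^{-1}=\kappa_M(gmg^{-1})$, such that the operators $\dot w:\Phi\mapsto g\Phi\gamma_g^{-1}$ depend only on $w=gK_M$ and multiply according to a cocycle $\natural$ inflated from $\Omega$. The operators $T_w=\Theta_{C_0|wC_0}\dot w$ form a basis of the Hecke algebra of $(K_{C_0},\kappa_{C_0})$. For each simple reflection $s$,
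\[(T_s-q_s^{1/2})(T_s+q_s^{-1/2})=0,\qquad q_s>1.\]
\end{enumerate}

This is the structure established by Adler, Fintzen, Mishra and Ohara in \cite[\S3]{AFMO1}. Their axioms are verified for depth-zero types in \cite[\S5]{AFMO1}, and for Kim--Yu types in \cite[\S4]{AFMO2}.

Let $\ep:W_\aff\to\{\pm1\}$ be a character, with stabilizers $\Omega_\ep$ and $\wN_\ep$. Let $\xi$ be a simple $\BC[\Omega_\ep,\natural]$-module. Let each $T_s$ act on $\xi$ by $\ep(s)q_s^{\ep(s)/2}$, and induce to the whole Hecke algebra. By Clifford theory the result is simple. We denote by $\pi(\ep,\xi)$ the corresponding representation of $G$. Let $\kappa_{\ep,\xi}$ be the $\kappa_M$-isotypic representation of $\wN_\ep$ whose multiplicity space, under the operators $\dot w$, is $\xi\otimes\ep$.

For $a\in A_M$ fixing $\ep$, put
\[\nu_\ep(a)=\prod_tq_t^{\ep(t)/2}.\]
The product is over the reflections $t$ whose mirrors separate a chamber $C$ from $aC$, and $q_t=q_s$ when $t$ is conjugate to $s$. By periodicity it does not depend on $C$. Define
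\begin{equation}\label{Xep}
X_\ep=\{x\in X^M:\ \chi_{P,x}(a)=\nu_\ep(a)\text{ for all }P\in\CP(M)\text{ and all $P$-positive $a$ fixing }\ep\}.
\end{equation}
This set is stable under $M$ and $\wN_\ep$.

\subsection{The multiplicity formula}
Let $\CV=\Hom_{K_M}(\kappa_M,\CS(X^M,\CL))$, with the inner product given by summing over $K_M$-orbits. Let $\CW_C\subset\Hom_{K_C}(\kappa_C,\CS(X))$ be the subspace supported on $X^MK_C$. By Lemma \ref{core}, restriction to $X^M$ followed by multiplication by $\vol(xK_C)^{1/2}$ is an isometry of $\CW_C$ onto $\CV$. These isometries respect the operators $\dot w$, and we use them as identifications. The \emph{compression} of an operator is its restriction to $\CW_C$, followed by the orthogonal projection onto the relevant $\CW_{C'}$.

\begin{lem}\label{compress}
The compression of $\Theta_{C'|C}$ is multiplication by a positive function $c_{C'|C}=c_{C|C'}$ on $X^M/K_M$. These functions are multiplicative along segments in a $P$-positive direction. For $P$-positive $a$, we have $c_{aC|C}(x)=\chi_{P,x}(a)$.
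\end{lem}
\begin{proof}
Choose $P$ such that $C'$ lies in a $P$-positive direction from $C$, and write $N_C=K_C\cap N$. By (T1), the average over $K_{C'}$ reduces to an average over $N_{C'}$. Lemma \ref{core}(a) then gives
\[c_{C'|C}(x)=[N_{C'}:N_C]^{1/2}\ \frac{\vol(xN_C)}{\vol(xN_{C'})}\ \Bigl(\frac{\vol(xK_{C'})}{\vol(xK_C)}\Bigr)^{1/2}.\]
Each factor is multiplicative. For $C'=aC$, the three factors are $\delta_P(a)^{1/2}$, $\delta_{P_x}(a)\delta_P(a)^{-1}$ and $1$. The symmetry follows from $\Theta_{C'|C}^*=\Theta_{C|C'}$.
\end{proof}

Let $\CC\subset\Hom_{K_{C_0}}(\kappa_{C_0},\CS(X))$ be the sum of the finite-dimensional Hecke submodules. By Proposition \ref{key}(a), it is contained in $\CW_{C_0}=\CV$. Let $\CV_\ep$ be the space of $\Phi\in\CV$ which are supported on $X_\ep$ and satisfy $\dot w\Phi=\ep(w)\Phi$ for all $w\in W_\aff$.

\begin{prop}\label{decomp}
We have $\CC=\bigoplus_\ep\CV_\ep$. The operator $T_s$ acts on $\CV_\ep$ by $\ep(s)q_s^{\ep(s)/2}$, and $T_w$ acts on $\CC$ by $\dot w$ for $w\in\Omega$.
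\end{prop}
\begin{proof}
On $\CC$, the operator $T_w$ equals its compression $c_w\dot w$, where $c_w=c_{C_0|wC_0}$. For $w\in\Omega$, the operator $T_w$ is unitary by (T2). So $c_w\le1$, with equality on the support of $\CC$. Hence $T_w=\dot w$ on $\CC$.

For a simple reflection $s$, the operator $c_s\dot s$ is self-adjoint, so $c_s$ commutes with $\dot s$. Thus $T_s^2=c_s^2$ on $\CC$. Since $q_s\ne1$, the operator $T_s$ is a polynomial in $T_s^2$. So the $T_s$ commute with one another on $\CC$. On a joint eigenspace, write $T_s=\ep(s)q_s^{\ep(s)/2}$. Positivity of $c_s$ gives $\dot s=\ep(s)$ there, so $\ep$ is a character of $W_\aff$. Let $a$ be $P$-positive and fix $\ep$. A reduced expression shows that $T_a$ acts on this eigenspace by $\nu_\ep(a)\dot a$. By Lemma \ref{compress}, it also acts by $\chi_{P,x}(a)\dot a$. So the eigenspace is contained in $\CV_\ep$.

Conversely, let $\Phi\in\CV_\ep$, and take $a$ as above. A generic segment in the direction of $a$ meets successive chambers $C_0,C_1,\dots,C_l=aC_0$. Put $\Theta_i=\Theta_{C_{i-1}|C_i}$ and $c_i=c_{C_{i-1}|C_i}$. We bound $c_i$ on the support of $\Phi$.
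\begin{itemize}
\item If the $i$-th wall is not a mirror, then $\Theta_i$ is unitary by (T2). So $c_i\le1$.
\item Suppose that the $i$-th wall is the mirror of $t$. By (T2), the operator $\Theta_i\dot t$ is unitarily conjugate to some $T_s$. So it is self-adjoint, with eigenvalues $q_t^{1/2}$ and $-q_t^{-1/2}$. Its compression is $c_i\dot t$, and $c_i$ commutes with $\dot t$. The restriction of $\Phi$ to a level set of $c_i$ is then an eigenvector of the compression, with eigenvalue $\ep(t)c_i$. So $c_i\le q_t^{\ep(t)/2}$.
\end{itemize}
The product of these upper bounds is $\nu_\ep(a)$. The product of the $c_i(x)$ is $\chi_{P,x}(a)$. The two products are equal on $X_\ep$, so every bound is attained on the support of $\Phi$.

In the first case, compression does not decrease the norm of $\Theta_i\Phi$. In the second case, the Rayleigh quotient of $\Theta_i\dot t$ at $\Phi$ is an extreme eigenvalue, so $\Phi$ is an eigenvector. In both cases $\Theta_i$ maps $\Phi\in\CW_{C_i}$ to a constant multiple of $\Phi\in\CW_{C_{i-1}}$.

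The space $\CV_\ep$ is stable under $\dot a$. Hence $T_a=\Theta_1\cdots\Theta_l\dot a$ preserves $\CV_\ep$ and acts on it by $\nu_\ep(a)\dot a$, which is locally finite. By \eqref{theta}, the operator $T_a$ is a nonzero multiple of $\theta_P(a)$. Proposition \ref{key}(a) gives $\CV_\ep\subset\CC$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}]
By Proposition \ref{decomp} and Clifford theory, every simple submodule of $\CC$ corresponds to some $\pi(\ep,\xi)$, and
\[\Hom_G(\pi(\ep,\xi),\CS(X))=\Hom_{\BC[\Omega_\ep,\natural]}(\xi,\CV_\ep)=\Hom_{\wN_\ep}(\kappa_{\ep,\xi},\CS(X_\ep,\CL)).\]
The $\wN_\ep$-orbits in $X_\ep$ are compact and open. Frobenius reciprocity on each orbit gives the formula.
\end{proof}

\begin{example}
Let $G$ be split, almost simple and simply connected, with root system $R$ and Weyl group $W$. Let $H$ be a connected reductive subgroup containing the split maximal torus $T$, with root system $R_H$, and let $\eta=1$. For the Iwahori block, $M=T$, $\Omega=1$ and $X^T=W_H\backslash W$.

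At the base point, $b_\alpha=\frac12$ for $\alpha\in R_H$, and $b_\alpha=-\frac12$ otherwise. This point lies in $X_\ep$ exactly when $\ep$ is $1$ on the affine reflections with gradient in $R_H$ and $-1$ on all others. Such a character exists if and only if $R_H$ is $W$-stable. In that case $\CS(X)$ has exactly one irreducible Iwahori-spherical subrepresentation, and otherwise it has none. The first case includes $H=T$, which gives the Steinberg representation, the non-symmetric pair $(G_2,\mathrm{SL}_3)$, and the non-spherical pair $(F_4,\mathrm{Spin}_8)$.
\end{example}

\end{document}
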